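\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newcommand{\Dist}{\operatorname{Dist}}
\newcommand{\BB}{\operatorname{BB}}
\newcommand{\wt}{\operatorname{wt}}
\newcommand{\N}{\mathbb{N}}
\title{Cannon--Thurston maps, maximal subgroup distortion,\\ and Turing machines}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
\noindent We construct a hyperbolic group with a rank-two free subgroup that has a Cannon--Thurston map and whose distortion is the busy beaver function. No finitely generated subgroup of a finitely presented group is more distorted, and the subgroup has undecidable membership problem. More generally, the space function of any Turing machine occurs as the logarithm of the distortion of such a subgroup. Together with a converse, this determines which functions, from doubly exponential upwards and subject to a regularity condition, are distortion functions in hyperbolic groups.

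\medskip\noindent\textbf{2020 Mathematics Subject Classification: 20F67, 20F10, 20F06}
\end{abstract}

\section{Introduction}\label{intro}

A quasiconvex subgroup of a hyperbolic group is hyperbolic, and its boundary embeds in that of the ambient group. Cannon \& Thurston \cite{CT} discovered that a map of boundaries can survive the loss of quasiconvexity: the fiber of a closed fibered hyperbolic 3-manifold gives a sphere-filling curve. For hyperbolic groups $\Lambda\leq\Gamma$, one says that the \emph{Cannon--Thurston map} $\partial\Lambda\to\partial\Gamma$ exists when the inclusion extends continuously to $\Lambda\cup\partial\Lambda\to\Gamma\cup\partial\Gamma$. Mitra (now Mj) proved that it exists for infinite normal subgroups \cite{Mnormal}, and for vertex groups of graphs of hyperbolic groups with quasi-isometrically embedded edge groups \cite{Mtrees}. Baker \& Riley \cite{BR1} showed that it need not exist.

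The failure of quasiconvexity is measured by the \emph{distortion function}
\[
\Dist_\Lambda^\Gamma(n)\ :=\ \max\{\,|g|_\Lambda \mid g\in\Lambda,\ |g|_\Gamma\leq n\,\},
\]
where $|\cdot|$ denotes word length. Write $f\preceq g$ if there is a $C$ with $f(n)\leq Cg(Cn+C)+Cn+C$ for all $n$, and $f\simeq g$ if $f\preceq g\preceq f$. Distortion is well defined up to $\simeq$. Throughout, $\log x$ means $\log_2\max\{x,1\}$.

How much distortion is compatible with a Cannon--Thurston map? Brady, Dison \& Riley \cite{BDR} built the \emph{hyperbolic hydra}, whose free subgroups outgrow any prescribed primitive recursive function, and Baker \& Riley \cite[Theorem 1.1]{BR2} proved that these subgroups have Cannon--Thurston maps. To our knowledge no greater distortion has since been established for hyperbolic subgroups of hyperbolic groups, with or without a boundary map. Dani \& Riley \cite{DR1} realized $\exp^k(n^{p/q})$ by free subgroups, and Halder, Mj \& Sardar \cite{HMS} gave heavily distorted examples without Cannon--Thurston maps.

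Non-recursive distortion does occur for the kernels in the Rips construction \cite{Rips}. Indeed, Dani \& Riley \cite{DR2} recently realized $2^{T(n)^3}$ by such kernels whenever $T(n)\geq n$ is the time function of a nondeterministic Turing machine and $T^3$ is superadditive. But those kernels are not finitely presentable, so are not hyperbolic. Kazachkov \cite{Kaz} has found free subgroups with undecidable membership problem in right-angled Artin groups, where it is the ambient group that is not hyperbolic.

To state our results, let $M$ be a deterministic Turing machine with one, one-way infinite, tape. It need not halt on every input. Its \emph{space function} $S_M(n)$ is the least integer $S\geq n$ such that $M$ uses at most $S$ cells on every input of length at most $n$ \emph{on which it halts}. A universal machine $U$ simulates $M$, in no less space, from a description of $M$ followed by a block encoding of the input. So $S_M\preceq S_U$ for all $M$. We call $\BB:=S_U$ the \emph{busy beaver function}.

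\begin{thm}\label{max}
Every non-elementary torsion-free hyperbolic group $H$ is a subgroup of a hyperbolic group $G$ such that the Cannon--Thurston map $\partial H\to\partial G$ exists and $\Dist_H^G\simeq\BB$. Moreover:
\begin{enumerate}
\item[(i)] $\Dist_{H'}^{G'}\preceq\Dist_H^G$ for every finitely generated subgroup $H'$ of every finitely presented group $G'$;
\item[(ii)] $\Dist_H^G$ eventually exceeds each recursive function;
\item[(iii)] the membership problem for $H$ in $G$ is undecidable.
\end{enumerate}
If $H$ is free of rank two, then $G$ can be taken to be a $C'(1/6)$ group.
\end{thm}

By (i), the distortion here cannot be increased. Parts (ii) and (iii) appear to be new for hyperbolic subgroups of hyperbolic groups even without the boundary map.

Mj \cite{Msurvey} asked whether each increasing $f$ gives the distortion $\exp f$ of a hyperbolic subgroup of a hyperbolic group. There are only countably many such pairs of groups, so the problem is to say which $f$ do. Theorem~\ref{max} is derived from the following.

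\begin{thm}\label{space}
For every Turing machine $M$ there is a $C'(1/6)$ group $\Gamma$ with a rank-two free subgroup $\Lambda$ such that the Cannon--Thurston map $\partial\Lambda\to\partial\Gamma$ exists and
\[
\log\Dist_\Lambda^\Gamma\ \simeq\ S_M .
\]
If $f\simeq S_M$ is non-decreasing, and $n\leq f(n)$ and $2f(n)\leq f(Cn+C)$ for some $C$ and all $n$, then $\Dist_\Lambda^\Gamma\simeq2^f$.
\end{thm}

Any non-decreasing $f(n)\geq n$ that can be computed in space $O(f(n))$ is equivalent to a space function. So we obtain, for instance, $2^{n\log n}$, $2^{n^\pi}$, and $2^{n^\beta}$ for all algebraic $\beta\geq1$. Powers of nondeterministic time functions $T(n)\geq n$ are also equivalent to space functions, as one sees by searching through computations in order of length. So all the functions $2^{T^3}$ of \cite{DR2} are realized by free subgroups.

Space functions are close to being the only possibility.

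\begin{thm}\label{converse}
If $H$ is a finitely generated subgroup of a hyperbolic group $G$, then there is a Turing machine $M$ with
\[
\log\Dist_H^G(n)\ \preceq\ S_M(n)\ \preceq\ \bigl(n+\log\Dist_H^G(n)\bigr)^2 .
\]
Consequently, if $f$ is non-decreasing, and $n\leq f(n)$ and $f(n)^2\leq f(Cn+C)$ for some $C$ and all $n$, then the following are equivalent, each understood up to $\simeq$:
\begin{enumerate}
\item[(a)] $2^f$ is the distortion of a finitely generated subgroup of a hyperbolic group;
\item[(b)] $2^f$ is the distortion of a rank-two free subgroup of a hyperbolic group, for which the Cannon--Thurston map exists;
\item[(c)] $f$ is the space function of a Turing machine.
\end{enumerate}
\end{thm}

The condition on $f$ holds for $2^n$, and for $2^{g(n)}$ whenever $g(n)\geq n$ is superadditive. In this range, then, having a Cannon--Thurston map places no restriction on distortion. We do not know whether (a) implies (b) in general; the square in Theorem~\ref{converse} is what stands in the way.

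Distortion shows itself in the \emph{modulus of continuity} $\varepsilon(\eta)$ of the boundary map, which is the supremum of the distances between images of points at most $\eta$ apart. Baker \& Riley \cite[Corollary 1.3]{BR2} obtained the following estimate for primitive recursive $f$, with groups depending on $f$.

\begin{cor}\label{wild}
For the groups of Theorem~\ref{max}, with any visual metrics on their boundaries, every positive recursive function $f$ satisfies $\varepsilon(1/f(n))\geq1/n$ for all sufficiently large $n$.
\end{cor}

Our relations imitate a machine, in the tradition of Novikov, Boone and \cite{SBR}, and are padded with Rips's noise words \cite{Rips}. As in \cite{BDR, DR1}, only some of the generators conjugate noise to noise. Here the subgroup is the noise group itself. It stays free because determinism gives each edge of a certain coset graph exactly one derivation. Our proof of this is a version of the path-reduction arguments of McCammond \& Wise \cite{MWper}. From \cite{BR2} we take the idea of playing the problem off against an auxiliary inclusion to which one of Mitra's theorems applies.

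\emph{The organization of this article.} Section~\ref{background} collects background. Section~\ref{groups} defines the groups, Section~\ref{existence} shows that they have Cannon--Thurston maps, and Section~\ref{distortion} computes their distortion, which completes Theorem~\ref{space}. Theorem~\ref{converse} is proved in Section~\ref{range}, and Theorem~\ref{max} and Corollary~\ref{wild} in Section~\ref{wildness}.

\section{Mitra's Lemma and small cancellation}\label{background}

We write $e$ for the identity and $[g,h]_G$ for a geodesic in the Cayley graph of $G$. We will use two results of Mitra. For the first, see also \cite[Lemma 3.1]{BR2}.

\begin{lemma}[\cite{Mnormal}]\label{mitra}
For hyperbolic groups $H\leq G$, the Cannon--Thurston map exists if and only if for each $r$ there is an $r'$ with the following property. If $g,h\in H$ and some $[g,h]_G$ passes within $r$ of $e$ in $G$, then every $[g,h]_H$ passes within $r'$ of $e$ in $H$.
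\end{lemma}

\begin{thm}[\cite{Mtrees}]\label{trees}
Suppose a hyperbolic group is the fundamental group of a finite graph of hyperbolic groups whose edge groups are quasi-isometrically embedded in their vertex groups. Then the inclusion of each infinite vertex group has a Cannon--Thurston map.
\end{thm}

Fix a finite $C'(1/30)$ presentation whose relators have length at most $\rho$. The group it presents is hyperbolic. A \emph{part} of a relator is a subword of a cyclic permutation of that relator or of its inverse. Call a word \emph{taut} if it is freely reduced and none of its subwords is a part making up more than $9/10$ of a relator. Geodesic words are taut.

\begin{lemma}\label{taut}
\begin{enumerate}
\item[(i)] A non-empty taut word does not represent $e$.
\item[(ii)] If two paths in the Cayley graph have taut labels and the same endpoints, then each vertex of either is within $\rho$ of a vertex of the other.
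\item[(iii)] There is a $C$ such that every taut word representing $g$ has length at most $C(|g|+1)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Part (i) is Greendlinger's Lemma \cite[Chapter V]{LS}.

For (ii), fill the bigon with a reduced van Kampen diagram. By \cite[Theorem 9.4]{MW}, this is a point, a single 2-cell, or a ladder, or else it has at least three spurs or shells. A \emph{shell} is a 2-cell bounded by an arc of the diagram's boundary together with at most three pieces. A \emph{ladder} is a chain of 2-cells and edges in which only consecutive members meet, with a spur or shell at each end.

The boundary arc of a shell is more than $9/10$ of a relator. So, by tautness, each such arc has a corner of the bigon in its interior, and the tip of each spur is a corner. There are therefore at most two spurs or shells. In the case of a ladder, the corners lie in the two end members, so both paths meet every member. This gives (ii).

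For (iii), a taut path is embedded by (i), and lies in the $\rho$-neighborhood of a geodesic by (ii).
\end{proof}

\section{Sweeping machines and their groups}\label{groups}

Let $T$ be a finite alphabet containing a marker $\#$ and at least one other letter, and let $T^*$ be the set of positive words on $T$. If $v=u\#w\in T^*$, where $w$ contains no $\#$, then for $z\in T^*$ define
\[
\iota_z(v)\ :=\ u\,z\,\#\,w .
\]
Each $\iota_z$ is injective, and $\iota_{z_1z_2}=\iota_{z_2}\circ\iota_{z_1}$.

A \emph{sweeping machine} consists of $T$, a finite set $Q$ of states, and a function
\[
\tau:Q\times T\ \to\ \bigl(Q\times(T\cup T^2)\bigr)\cup\{\mathrm{halt}\}.
\]
A \emph{configuration} is a pair $(q,v)\in Q\times T^*$, and its length is $|v|$. For $x\in T$, the configuration $(q,vx)$ is \emph{final} if $\tau(q,x)=\mathrm{halt}$. If instead $\tau(q,x)=(q',z)$ and $v$ contains $\#$, then $(q,vx)$ has the \emph{successor} $(q',\iota_z(v))$. No other configuration has a successor. A configuration \emph{halts} if taking successors leads to a final one. Lengths never decrease along the way.

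Let $S^*(n)$ be the maximum of $n$ and the lengths of the final configurations reached from configurations of length at most $n$. All configurations count here, including meaningless ones, so the next lemma needs a little care.

\begin{lemma}\label{machine}
For every Turing machine $M$ there is a sweeping machine with $S^*\simeq S_M$.
\end{lemma}

\begin{proof}
Our machine will write $\#$ when it reads $\#$, and will never write $\#$ otherwise. Regard $u\#w'\#w$, where $w$ and $w'$ contain no $\#$, as a tape holding $w'$ followed by the reverse of $w$, with the head just after $w'$. A step replaces the scanned cell by one or two cells and moves on. When $w$ is exhausted, the machine reads $\#$ and passes from $u\#w'\#$ to $u\#\#w'$; that is, the head turns around. So the head sweeps back and forth, detecting the ends of the tape, and $u$ plays no role. The state records the direction of the sweep.

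Give each cell an input track, which is never altered, and a work track. Let $y$ be the longest blank-free prefix of the input track. The machine cycles through three phases, changing phase only at turns.
\begin{itemize}
\item \emph{Set-up.} In one rightward sweep, overwrite the work track with the initial configuration of $M$ on $y$.
\item \emph{Simulation.} Run $M$ on the work track, at one step per pair of sweeps. Halt if $M$ halts. If $M$ tries to leave the right-hand end of the tape, go to the next phase.
\item \emph{Growth.} In one leftward sweep, attach one blank cell at the right-hand end. Then return to set-up.
\end{itemize}
Two letters are written only when that cell is attached.

If $M$ halts on $y$, then the set-up configuration whose tape holds $y$ and one blank cell halts, with at least as many cells as $M$ uses. So $S_M(n)\leq S^*(n+3)$.

Now take any halting configuration of length at most $n$. At most one cell is added before the first set-up phase that begins at a turn, if there is one. From then on the machine correctly simulates $M$ on a fixed input of length at most $n+1$. It adds a cell only when $M$ needs it, and halts only if $M$ does. So $S^*(n)\leq n+1+S_M(n+1)$.
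\end{proof}

Fix a sweeping machine. Our generators are the \emph{noise letters} $b_1,b_2$, the \emph{tape letters} $x\in T$, and the \emph{function letters}, namely the states $q\in Q$ and a letter $j_z$ for each $z\in T$. Let $J_z:=j_z$ for $z\in T$, and $J_{z_1z_2}:=j_{z_1}j_{z_2}$. For each tape letter $x$ and function letter $a$, define a word $R_{x,a}$ by
\[
R_{x,j_z}:=\begin{cases} j_z\,x & \text{if } x\neq\#,\\ z\,\# & \text{if } x=\#,\end{cases}
\qquad
R_{x,q}:=\begin{cases} J_z\,q'\,J_z^{-1}x & \text{if }\tau(q,x)=(q',z),\\ x & \text{if }\tau(q,x)=\mathrm{halt}.\end{cases}
\]
These words are non-empty and reduced, and have length at most $6$.

Choose an integer $P\geq6$, put $L:=100P$, and choose positive words $W_{x,i}$, $U_{x,a}$, $V_{x,a}$ on $b_1,b_2$, each of length $L$, so that
\begin{equation}\label{unique}
\text{no word of length $P$ occurs in two different places among them.}\tag{$*$}
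\end{equation}
For large $P$ they can be cut from a de Bruijn word, which has length more than $2^P$ and no repeated subword of length $P$. Let $\Gamma$ be the group with the above generators and the relations
\begin{align}
x\,b_i\,x^{-1}&\ =\ W_{x,i} && (x\in T,\ i=1,2),\label{rel1}\\
x\,a&\ =\ U_{x,a}\,R_{x,a}\,V_{x,a} && (x\in T,\ a\text{ a function letter}),\label{rel2}
\end{align}
and let
\[
\Lambda\ :=\ \langle b_1,b_2\rangle\ \leq\ \Gamma .
\]

The relators have length between $L$ and $\rho:=2L+8$. Any part of length $3P$ includes $P$ consecutive letters from one of the chosen words or its inverse, and by \eqref{unique} these determine the relator, the orientation and the position. So pieces have length less than $3P$, and the presentation is $C'(1/30)$.

Let $\Gamma_0$ be the group generated by the noise and tape letters, subject to \eqref{rel1} alone, and let $\pi:\Gamma_0\to\Gamma$ be the natural map. The presentation of $\Gamma_0$ is also $C'(1/30)$. As $W_{x,1}$ and $W_{x,2}$ do not commute, $\Gamma_0$ is a multiple HNN-extension of the free group $F:=F(b_1,b_2)$, with $xFx^{-1}\leq F$ for all $x\in T$. Finitely generated subgroups of $F$ are undistorted. So, by Theorem~\ref{trees}, \emph{the inclusion $F\leq\Gamma_0$ has a Cannon--Thurston map.}

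Define a labelled directed graph $Y$ with vertex set $T^*$, whose \emph{root} is the empty word. At each vertex $v$ it has:
\begin{itemize}
\item loops labelled $b_1$ and $b_2$;
\item an edge to $vx$ labelled $x$, for each $x\in T$;
\item an edge to $\iota_z(v)$ labelled $j_z$, for each $z\in T$, provided $v$ contains $\#$;
\item a loop labelled $q$, for each $q\in Q$ such that $(q,v)$ halts.
\end{itemize}
Edges of the last two kinds are \emph{function edges}. Distinct edges with the same label have distinct initial vertices and distinct terminal vertices. So a word can be read from a given vertex in at most one way.

\begin{lemma}\label{closed}
The word $xa$ can be read from $v$ in $Y$ if and only if $R_{x,a}$ can. In that case the two paths end at the same vertex.
\end{lemma}

\begin{proof}
If $a=j_z$ and $x\neq\#$, then each is readable exactly when $v$ contains $\#$, and they end at $\iota_z(vx)=\iota_z(v)x$. If $a=j_z$ and $x=\#$, then both are readable and end at $vz\#$. If $a=q$ and $\tau(q,x)=\mathrm{halt}$, then both are readable and end at $vx$. Finally, if $\tau(q,x)=(q',z)$, then each is readable exactly when $v$ contains $\#$ and $(q',\iota_z(v))$ halts, and they end at $vx$.
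\end{proof}

A function edge $\xi$, labelled $a$ say, starts at a non-empty word $vx$. Its \emph{expansion} is the path from $vx$ labelled
\[
x^{-1}\,U_{x,a}\,R_{x,a}\,V_{x,a}.
\]
By Lemma~\ref{closed} this path exists and has the same endpoints as $\xi$.

Repeatedly replacing function edges by their expansions terminates. Indeed, the expansion of a $j_z$-edge has at most one function edge, and that is a $j_z$-edge starting at a shorter word. The expansion of a $q$-loop has, apart from $j_z$-edges, at most one function edge, and that is the loop for the successor configuration.

So every path $\gamma$ in $Y$ has an \emph{unfolding}, which is a path with the same endpoints and no function edges. The \emph{value} of $\gamma$ is the element of $\Gamma_0$ represented by the label of its unfolding. By \eqref{rel2}, $\pi$ sends the value to the element of $\Gamma$ represented by the label of $\gamma$. Call two paths \emph{equivalent} if they have the same endpoints and the same value.

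\begin{lemma}\label{value}
If $\gamma$ runs from the root to $v$, then its value lies in $Fv$. More precisely, the value is $g_1\cdots g_mv$, where there is one $g_k\in F$ for each noise edge of the unfolding, and $|g_k|_F=L^{|u|}$ if that edge is at the vertex $u$.
\end{lemma}

\begin{proof}
Write the label of the unfolding as a telescoping product, in which an edge from $u$ to $u'$ labelled $s$ contributes $usu'^{-1}$. Tape edges contribute $e$. By \eqref{rel1}, $ub_iu^{-1}$ equals a positive word of length $L^{|u|}$ on $b_1,b_2$.
\end{proof}

\section{Cannon--Thurston maps for machine groups}\label{existence}

The plan is to find paths in $Y$ that are close to geodesic in $\Gamma$ and whose unfoldings are close to geodesic in $\Gamma_0$. Call a path $\gamma$ in $Y$ \emph{tight} when the following hold.
\begin{enumerate}
\item[(T1)] Its label is freely reduced.
\item[(T2)] No subword of its label is a part making up more than half of a relator \eqref{rel1}.
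\item[(T3)] Neither $\gamma$ nor $\gamma^{-1}$ has a subpath labelled $U'^{-1}xa$ or $aV'^{-1}$ in which the $a$-edge starts at a word ending in $x$, and $U'$ is a prefix of $U_{x,a}$, or $V'$ is a suffix of $V_{x,a}$, of length more than $L/2$.
\end{enumerate}
Shortest paths need not satisfy (T3), so we minimize a weight instead of length.

\begin{lemma}\label{tighten}
Every path in $Y$ is equivalent to a tight path whose label is taut for $\Gamma$.
\end{lemma}

\begin{proof}
Give noise and tape edges weight $1$, and let the weight of a path be the sum of the weights of its edges. Recursively, give a function edge $\xi$ the weight of its expansion minus $L$. Abbreviating the label of the expansion to $x^{-1}URV$, and writing $\wt(R)$ for the weight of the subpath labelled $R$, we have
\[
\wt(\xi)\ =\ \wt(R)+L+1 .
\]
Weights are positive integers, so we may choose $\gamma$ of least weight in its equivalence class. It satisfies (T1).

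A part making up more than half of a relator \eqref{rel1} includes a letter of $W_{x,i}^{\pm1}$. That relator labels a loop of trivial value at every vertex of $Y$, so a subpath of $\gamma$ labelled by this part lies along such a loop. Going around the loop the other way would lower the weight. This gives (T2).

For (T3), let $k>L/2$ be the length of $U'$ or $V'$, and write $U=U'U''$ or $V=V''V'$. Replacing $U'^{-1}xa$ by $U''RV$ changes the weight by $L-2k-2$. Replacing $aV'^{-1}$ by $x^{-1}URV''$ changes it by $L-2k$. Both replacements give equivalent paths of lower weight, so neither is available.

It remains to exclude a subpath $\sigma$ labelled by more than $9/10$ of a relator $URVa^{-1}x^{-1}$. The complementary part has length less than $L/4$, so it cannot meet both $R$ and $a^{-1}x^{-1}$. Hence $\sigma$ includes the whole of one of them. By Lemma~\ref{closed}, $\sigma$ lies along a loop in $Y$ labelled by the relator, and this loop has trivial value by the definition of expansion. Let $\sigma'$ be the rest of the loop, and let $\xi$ be the edge corresponding to the displayed $a$. If $\xi$ is on $\sigma$, then
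\[
\wt(\sigma')\ \leq\ \wt(R)+L/4\ <\ \wt(\xi)\ \leq\ \wt(\sigma).
\]
If $\xi$ is on $\sigma'$, then $\sigma$ includes $R$, and
\[
\wt(\sigma')\ \leq\ \wt(R)+L+1+L/4\ <\ \wt(R)+9L/5-6\ \leq\ \wt(\sigma).
\]
Either way, replacing $\sigma$ by $\sigma'^{-1}$ lowers the weight, which is a contradiction.
\end{proof}

\begin{cor}\label{injective}
The map $\pi$ is injective on the subset $FT^*$ of $\Gamma_0$. In particular, $\Lambda$ is free on $b_1,b_2$.
\end{cor}

\begin{proof}
Suppose $\pi(gv)=\pi(g'v')$ with $g,g'\in F$ and $v,v'\in T^*$. The word $v^{-1}g^{-1}g'v'$ labels a path from $v$ to $v'$ in $Y$. An equivalent path with taut label is empty, by Lemma~\ref{taut}(i). So its value $(gv)^{-1}g'v'$ is trivial in $\Gamma_0$.
\end{proof}

From now on we identify $F$ with $\Lambda$.

\begin{lemma}\label{unfold}
Let $\gamma$ be tight, and let $\widetilde\gamma$ be a path in the Cayley graph of $\Gamma_0$ labelled by the unfolding of $\gamma$. Then each vertex of $\widetilde\gamma$ is within $\rho':=3L+\rho$ of every geodesic in $\Gamma_0$ joining the endpoints of $\widetilde\gamma$.
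\end{lemma}

\begin{proof}
Let $\gamma^*$ be the free reduction of $\widetilde\gamma$. By Lemma~\ref{taut}(ii), it is enough to show that $\gamma^*$ is taut for $\Gamma_0$ and passes within $3L$ of every vertex of $\widetilde\gamma$.

Write $\gamma=\sigma_0\xi_1\sigma_1\cdots\xi_m\sigma_m$, where the $\xi_i$ are function edges, traversed in either direction, and the $\sigma_i$ contain none. If $m=0$, then (T1) and (T2) give the result, so assume $m\geq1$.

Call the words $U_{x,a}^{\pm1}$ and $V_{x,a}^{\pm1}$ introduced by expansions \emph{blocks}. By induction, a function edge traversed forwards unfolds to a word $x^{-1}U_{x,a}\cdots V_{x,a}$, in which consecutive blocks are separated by at most two tape letters and nothing else. So the label of $\widetilde\gamma$ is
\[
s_0Z_1s_1Z_2\cdots Z_ns_n,
\]
where the $Z_k$ are the blocks. Call the \emph{gap} $s_k$ \emph{inner} if it lies between two blocks coming from the same $\xi_i$, and \emph{outer} otherwise. An outer gap is some $\sigma_i$, with at most one tape letter attached at each end. Every block has an inner gap on at least one side. Freely reduce each gap, which deletes at most four of its letters. We make two claims about the result.

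\emph{Claim 1. If $Z_{k+1}=Z_k^{-1}$, then $s_k$ is non-empty.}

Across an inner gap we never have $Z_{k+1}=Z_k^{-1}$. To see this, consider the adjacent pairs of blocks that arise in unfolding $U_{x,a}R_{x,a}V_{x,a}$, other than those within the unfolding of one letter of $R_{x,a}$. The block following the initial $U_{x,a}$ is a $U$, a $V$ or a $V^{-1}$. The block preceding the terminal $V_{x,a}$ is a $U$, a $V$ or a $U^{-1}$. Blocks from consecutive function letters of $R_{x,a}$ could be mutually inverse only if those letters were, and $R_{x,a}$ is reduced. Induction does the rest.

Across an outer gap, $Z_{k+1}=Z_k^{-1}$ forces $\xi_i$ and $\xi_{i+1}$ to have mutually inverse labels, and $s_k$ to be $\sigma_i$ or the reduction of $x\sigma_ix^{-1}$. By (T1), $\sigma_i$ is non-empty and reduced, so $s_k$ is non-empty.

\emph{Claim 2. A gap cancels at most $L/2$ letters of an adjacent block, and an inner gap cancels none.}

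Inner gaps contain no noise letters. For an outer gap it suffices, by symmetry, to consider the block on its left. If that block is $V_{x,a}$ and the gap begins with $V'^{-1}$, then $\gamma$ contains $aV'^{-1}$. If the block is $U_{x,a}^{-1}$ and the gap begins with $U'$, then $\gamma$ contains $a^{-1}x^{-1}U'$. In both cases (T3) applies.

Now reduce $Z_ks_kZ_{k+1}$ by cancelling $s_k$ against $Z_k$, and then what is left of $s_k$ against $Z_{k+1}$. Further cancellation is possible only if this uses up $s_k$, so that
\[
Z_k=AX,\qquad s_k=X^{-1}X'^{-1},\qquad Z_{k+1}=X'A'.
\]
Suppose $P$ or more letters cancel between $A$ and $A'$. Then \eqref{unique} gives $Z_{k+1}^{-1}=Z_k$ and $X'^{-1}=X$. So the reduced word $s_k=X^{-1}X$ is empty, contrary to Claim 1.

It follows that a block loses fewer than $L/2+P$ letters at an outer gap and fewer than $P$ at an inner gap. Each block therefore keeps a \emph{core} of more than $L/2-2P=48P$ letters, and the reductions at different gaps do not interact. At most $3L$ letters are deleted at and around each gap. So $\gamma^*$ passes within $3L$ of every vertex of $\widetilde\gamma$.

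Finally, suppose a subword of $\gamma^*$ is a part of a relator \eqref{rel1}. By \eqref{unique} it cannot contain $P$ consecutive letters of a core. So it consists of a subword of a single gap, with fewer than $P$ letters on either side. By (T2), its length is at most $(L+3)/2+2+2P$, which is less than $9(L+3)/10$. Hence $\gamma^*$ is taut.
\end{proof}

\begin{prop}\label{CTprop}
The Cannon--Thurston map $\partial\Lambda\to\partial\Gamma$ exists.
\end{prop}

\begin{proof}
We verify the criterion of Lemma~\ref{mitra}. Suppose $g,h\in\Lambda$ and some $[g,h]_\Gamma$ passes within $r$ of $e$. By Lemma~\ref{tighten} there is a tight loop $\gamma$ at the root of $Y$ with value $g^{-1}h$ and with label taut for $\Gamma$. By Lemma~\ref{taut}(ii), the path from $g$ to $h$ in $\Gamma$ with this label has a vertex $p$ with $|p|_\Gamma\leq r+\rho$.

Let $\widetilde p\in\Gamma_0$ be $g$ times the value of the corresponding initial subpath of $\gamma$. Then $\pi(\widetilde p)=p$, and $\widetilde p\in FT^*$ by Lemma~\ref{value}. By Corollary~\ref{injective}, $\widetilde p$ belongs to a finite set that depends only on $r$. So $|\widetilde p|_{\Gamma_0}\leq r_1$ for some $r_1=r_1(r)$.

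Now $\widetilde p$ is a vertex of the path from $g$ to $h$ in $\Gamma_0$ labelled by the unfolding of $\gamma$. By Lemma~\ref{unfold}, $[g,h]_{\Gamma_0}$ passes within $r_1+\rho'$ of $e$. Since $F\leq\Gamma_0$ has a Cannon--Thurston map, Lemma~\ref{mitra} shows that $[g,h]_\Lambda$ passes within a distance of $e$ that depends only on $r$.
\end{proof}

\section{Distortion in machine groups}\label{distortion}

\begin{prop}\label{distprop}
$\log\Dist_\Lambda^\Gamma\simeq S^*$.
\end{prop}

\begin{proof}
\emph{The upper bound.} Suppose $g\in\Lambda$ and $|g|_\Gamma\leq n$. By Lemmas~\ref{tighten} and \ref{taut}(iii), $g$ is the value of a loop $\gamma$ at the root of length at most $m:=C(n+1)$. The endpoints of an edge of $Y$ differ in length by at most one, so the vertices of $\gamma$ have length at most $m$. Put $S:=S^*(m)\geq m$.

A $j_z$-edge starting at a word of length $k$ unfolds to a path of length at most $k(2L+3)$, through words of length at most $k+1$. A $q$-loop of $\gamma$ corresponds to a halting run. The configurations of that run are distinct and have length at most $S$, so there are at most $|Q||T|^{S+1}$ of them. Each contributes at most $2L+2$ noise and tape edges and at most four $j_z$-edges, all among words of length at most $S$.

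So the unfolding of $\gamma$ has length $2^{O(S)}$ and visits only words of length at most $S$. By Lemma~\ref{value}, $|g|_\Lambda\leq2^{O(S)}L^S$. Thus $\log\Dist_\Lambda^\Gamma\preceq S^*$.

\emph{The lower bound.} The elements $x^nb_1x^{-n}$ show that $\Dist_\Lambda^\Gamma(2n+1)\geq L^n$.

Suppose $(q,v)$ halts at $(q_f,v_f)$, where $|v|\leq n$. Then $vqv^{-1}$ labels a loop at the root, which is tight because it is reduced and has no noise letters. Its value $g\in\Lambda$ has $|g|_\Gamma\leq2n+1$. Its unfolding visits $v_f$, so the corresponding path from $e$ to $g$ in $\Gamma_0$ has a vertex in $Fv_f$.

That vertex is at distance at least $|v_f|$ from $F$, because the exponent sum of the tape letters is a homomorphism $\Gamma_0\to\mathbb{Z}$ that kills $F$. By Lemma~\ref{unfold}, $[e,g]_{\Gamma_0}$ has a point at distance at least $|v_f|-\rho'$ from $F$.

On the other hand, if triangles in $\Gamma_0$ are $\delta$-slim, then a geodesic lies within $\delta\log\ell+1$ of any path of length $\ell$ with the same endpoints \cite[III.H.1.6]{BH}. Applying this to the path $[e,g]_F$ gives
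\[
|v_f|\ \leq\ \delta\log|g|_\Lambda+\rho'+2 .
\]
Thus $S^*\preceq\log\Dist_\Lambda^\Gamma$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{space}]
Apply the construction to the sweeping machine of Lemma~\ref{machine}. The first assertion follows from Corollary~\ref{injective} and Propositions~\ref{CTprop} and \ref{distprop}.

For the second, write $D:=\Dist_\Lambda^\Gamma$. Both $f$ and $\log D$ grow at least linearly, so there is an $A$ with
\[
\log D(n)\leq Af(An+A)\qquad\text{and}\qquad f(n)\leq A\log D(An+A).
\]
Iterating the hypothesis on $f$ gives an $A'$ with $Af(n)\leq f(A'n+A')$. So there is an $A''$ with $\log D(n)\leq f(A''n+A'')$ and $f(n)\leq\log D(A''n+A'')$. Hence $D\simeq2^f$.
\end{proof}

\section{The range of distortion functions}\label{range}

Let $H$ be a finitely generated subgroup of a hyperbolic group $G$, and include the generators of $H$ among those of $G$. Choose $\delta$ so that Gromov products satisfy $(a\cdot b)_e\geq\min\{(a\cdot c)_e,(c\cdot b)_e\}-\delta$.

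A \emph{$K$-tree} for $g\in G$ is a rooted ordered binary tree, with at most $2^K$ leaves, whose nodes are labelled by elements of length at most $K$ in $G$. The root is labelled $g$. Each leaf is labelled by $e$, a generator of $H$, or the inverse of one. Every other node is labelled by the product of its children's labels.

If $g$ has a $K$-tree, then $g\in H$ and $|g|_H\leq2^K$. The converse below is a form of the fact that loops in hyperbolic groups have triangulations with logarithmically short chords; compare \cite{Gilman}.

\begin{lemma}\label{Ktree}
Suppose $g\in H$ has $|g|_G\leq n$ and $|g|_H=m$, where $m,n\geq1$. Then $g$ has a $K$-tree whenever $K\geq n+1+(2\delta+1)\lceil\log m\rceil$.
\end{lemma}

\begin{proof}
Let $e=g_0,\ldots,g_m=g$ be the vertices of $[e,g]_H$. Put $r_k:=|g_k|_G$ and
\[
E(i,j)\ :=\ r_i+r_j-2\min_{i\leq k\leq j}r_k .
\]
We have $(g_k\cdot g_{k+1})_e\geq\min\{r_k,r_{k+1}\}-1/2$. So repeated bisection and the hyperbolicity inequality give
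\[
|g_i^{-1}g_j|_G\ \leq\ E(i,j)+1+2\delta\lceil\log m\rceil .
\]
As $E(0,m)\leq n$, it suffices to show that an interval $[i,j]$ with $j-i\geq2$ and $E(i,j)\leq n$ can be split into two intervals on which $E\leq n$. We can then split repeatedly, labelling $[i,j]$ by $g_i^{-1}g_j$.

If the minimum of $r_k$ is attained at an interior point $k$, split there, since $E(i,k)+E(k,j)=E(i,j)$. Otherwise we may assume by symmetry that it is attained at $i$. Then $r_{i+1}=r_i+1$, and we split at $i+1$. We get $E(i,i+1)=1$, while $E(i+1,j)$ is $1$ if $r_j=r_i$ and is $E(i,j)-1$ if not.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{converse}]
Given $K$ in unary and a word $w$ of length at most $K$, an alternating Turing machine can check that $w$ has a $K$-tree as follows. It holds the current label and, in binary, the number of leaves beneath it. It guesses these data for the two children, checks them using Dehn's algorithm, and branches universally. This uses space $O(K)$, and the accepting computation trees have size $2^{O(K)}$.

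Ruzzo \cite{Ruzzo} proved that an alternating machine with space $S$ and tree-size $Z$ can be simulated by a deterministic machine in space $O(S\log Z)$. So the existence of a $K$-tree is decidable in space $O(K^2)$.

Let $M$ be the machine which, on input $w$, tries $K=|w|+1,|w|+2,\ldots$ in turn, and halts on finding that $w$ has a $K$-tree. It halts exactly when $w$ represents an element $g$ of $H$. By Lemma~\ref{Ktree} and the remark before it, the last $K$ tried satisfies
\[
\log|g|_H\ \leq\ K\ =\ O(|w|+1+\log|g|_H).
\]
The space used is at least $K$ and is $O(K^2)$. This proves the displayed inequalities of the theorem.

Now let $f$ be as in the theorem. That (b) implies (a) is trivial. If (a) holds, then $f\simeq\log\Dist_H^G$, so $f\preceq S_M\preceq f^2\preceq f$, which is (c). Finally, $2f(n)\leq f(n+2)^2\leq f(Cn+3C)$, so (c) implies (b) by Theorem~\ref{space}.
\end{proof}

\section{Maximal distortion and wildness of Cannon--Thurston maps}\label{wildness}

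To pass from free subgroups to general ones we use an amalgam, as is done in \cite{MO, DR1}. What needs checking is that the Cannon--Thurston map survives.

\begin{lemma}\label{amalgam}
Suppose $\Lambda$ is a rank-two free subgroup of a hyperbolic group $\Gamma$, and has a Cannon--Thurston map. Then each non-elementary torsion-free hyperbolic group $H$ lies in a hyperbolic group $G$ such that $\partial H\to\partial G$ exists and $\Dist_\Lambda^\Gamma\preceq\Dist_H^G$.
\end{lemma}

\begin{proof}
By \cite{Kap}, $H$ has a malnormal quasiconvex free subgroup of rank two. Identify it with $\Lambda$, and let $G:=H*_\Lambda\Gamma$. Then $H$ is hyperbolic relative to $\Lambda$ \cite[Theorem 7.11]{Bow}, and so $G$ is hyperbolic relative to $\Gamma$ \cite[Theorem 0.1]{Dah}. It follows that $G$ is hyperbolic and $\Gamma$ is undistorted in $G$ \cite{Osin}. The inequality on distortion holds because $\Lambda$ is undistorted in $H$.

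Let $X$ be a finite generating set for $H$. Given $g,h\in H$, let $g=c_0,\ldots,c_m=h$ be a geodesic in $H$ with respect to $X\cup\Lambda$. It is also a geodesic in $G$ with respect to $X\cup\Gamma$. For suppose a word on $X\cup\Gamma$ represents an element of $H$ and has a letter in $\Gamma\smallsetminus\Lambda$. By the normal form theorem, two such letters are separated by a subword representing an element of $\Lambda$, and so the word can be shortened.

In a relatively hyperbolic group, the vertices of a relative geodesic lie uniformly close to any ordinary geodesic with the same endpoints \cite[Lemma 8.8]{Hru}. So each $c_i$ is uniformly close to $[g,h]_H$ in $H$, and to $[g,h]_G$ in $G$. By hyperbolicity, $[g,h]_G$ lies in a uniform neighborhood of $\bigcup_i[c_i,c_{i+1}]_G$, and each $[c_i,c_{i+1}]_H$ lies in a uniform neighborhood of $[g,h]_H$.

Suppose $[g,h]_G$ passes within $r$ of $e$. In what follows, ``near'' means within a distance depending only on $r$. Some $[c_i,c_{i+1}]_G$ passes near $e$. By Lemma~\ref{mitra} it is enough to show that $[c_i,c_{i+1}]_H$ passes near $e$ in $H$.

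If $c_i^{-1}c_{i+1}\in X^{\pm1}$, this holds because balls in $G$ are finite. Otherwise $c_{i+1}\in c_i\Lambda$. As $\Gamma$ is quasiconvex in $G$, the coset $c_i\Gamma$ passes near $e$. This leaves finitely many possibilities for $c_i\Lambda=c_i\Gamma\cap H$, and we fix a representative $u$ of each. The geodesic from $u^{-1}c_i$ to $u^{-1}c_{i+1}$ passes near $e$ in $G$. The same is then true of the geodesics in $\Gamma$ (as $\Gamma$ is undistorted), in $\Lambda$ (by Lemma~\ref{mitra}), and in $H$ (as $\Lambda$ is undistorted). Translating by $u$ finishes the proof.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{max}]
Let $H'$ be a finitely generated subgroup of a finitely presented group $G'$. Consider the Turing machine $M$ which, given a word $w$ on the generators of $G'$, searches for a word on the generators of $H'$ together with a proof that it equals $w$. If it finds one, it halts with that word on its tape. Then
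\begin{equation}\label{ceiling}
\Dist_{H'}^{G'}\ \leq\ S_M\ \preceq\ \BB .
\end{equation}

Apply Theorem~\ref{space} to a universal machine to get $\Lambda\leq\Gamma$. If $H$ is free of rank two, take $H=\Lambda$ and $G=\Gamma$. Otherwise take $G$ from Lemma~\ref{amalgam}. The Cannon--Thurston map exists, and by \eqref{ceiling},
\[
\BB\ \simeq\ \log\Dist_\Lambda^\Gamma\ \preceq\ \Dist_H^G\ \preceq\ \BB .
\]
This proves the main assertion, and \eqref{ceiling} gives (i).

For (ii), let $f$ be recursive and, without loss of generality, increasing. The function $nf(n^2)+n^2$ is bounded above by a space function. So for some integer $C$ and all $n$,
\[
nf(n^2)+n^2\ \leq\ C\Dist_H^G(Cn+C)+Cn+C .
\]
For large $N$, taking $n=\lfloor N/C\rfloor-1$ gives $\Dist_H^G(N)>f(N)$.

For (iii), the word problem in $G$ is decidable. If membership in $H$ were too, then we could list the elements of $H$ in each ball of $G$ and find their lengths in $H$. So $\Dist_H^G$ would be recursive, contrary to (ii).
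\end{proof}

\begin{proof}[Proof of Corollary~\ref{wild}]
Let $r,s>1$ be the visual parameters on $\partial H$ and $\partial G$, and let $D:=\Dist_H^G$. By \cite[Theorem 1.2]{BR2}, there are $\alpha,\beta>0$ such that
\[
\varepsilon\bigl(\beta r^{-D(m)}\bigr)\ \geq\ \alpha s^{-m}\qquad\text{for all }m\geq0 .
\]
For large $n$ take $m:=\lfloor\log_s(\alpha n)\rfloor$. Then $\alpha s^{-m}\geq1/n$, and $n\leq c^m$ for a fixed integer $c$. The function $m\mapsto\max_{k\leq c^m}f(k)$ is recursive, so Theorem~\ref{max}(ii) gives $D(m)\geq f(n)$ for large $n$. Hence $\beta r^{-D(m)}\leq1/D(m)\leq1/f(n)$ for large $n$. Since $\varepsilon$ is non-decreasing, $\varepsilon(1/f(n))\geq1/n$.
\end{proof}

\begin{thebibliography}{99}
\bibitem{BR1} O. Baker and T. Riley, \emph{Cannon--Thurston maps do not always exist}, Forum Math. Sigma 1 (2013), e3.
\bibitem{BR2} O. Baker and T. Riley, \emph{Cannon--Thurston maps, subgroup distortion, and hyperbolic hydra}, arXiv:1209.0815.
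\bibitem{Bow} B. Bowditch, \emph{Relatively hyperbolic groups}, Internat. J. Algebra Comput. 22 (2012).
\bibitem{BDR} N. Brady, W. Dison and T. Riley, \emph{Hyperbolic hydra}, Groups Geom. Dyn. 7 (2013), 961--976.
\bibitem{BH} M. Bridson and A. Haefliger, \emph{Metric Spaces of Non-positive Curvature}, Springer, 1999.
\bibitem{CT} J. Cannon and W. Thurston, \emph{Group invariant Peano curves}, Geom. Topol. 11 (2007).
\bibitem{Dah} F. Dahmani, \emph{Combination of convergence groups}, Geom. Topol. 7 (2003).
\bibitem{DR1} P. Dani and T. Riley, \emph{Fractional distortion in hyperbolic groups}, arXiv:2403.08645.
\bibitem{DR2} P. Dani and T. Riley, \emph{The distortion of finitely generated subgroups in hyperbolic groups}, arXiv:2611.26326.
\bibitem{Gilman} R. Gilman, \emph{On the definition of word hyperbolic groups}, Math. Z. 242 (2002).
\bibitem{HMS} R. Halder, M. Mj and P. Sardar, \emph{Landing rays and ray Cannon--Thurston maps}, arXiv:2503.17815.
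\bibitem{Hru} G. C. Hruska, \emph{Relative hyperbolicity and relative quasiconvexity for countable groups}, Algebr. Geom. Topol. 10 (2010).
\bibitem{Kap} I. Kapovich, \emph{A non-quasiconvexity embedding theorem for hyperbolic groups}, Math. Proc. Cambridge Philos. Soc. 127 (1999).
\bibitem{Kaz} I. Kazachkov, \emph{The membership problem for right-angled Artin groups and mapping class groups}, arXiv:2611.37215.
\bibitem{LS} R. Lyndon and P. Schupp, \emph{Combinatorial Group Theory}, Springer, 1977.
\bibitem{MO} Y. Matsuda and S. Oguni, \emph{On Cannon--Thurston maps for relatively hyperbolic groups}, J. Group Theory 17 (2014).
\bibitem{MW} J. McCammond and D. Wise, \emph{Fans and ladders in small cancellation theory}, Proc. London Math. Soc. 84 (2002).
\bibitem{MWper} J. McCammond and D. Wise, \emph{Coherence, local quasiconvexity, and the perimeter of 2-complexes}, Geom. Funct. Anal. 15 (2005).
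\bibitem{Mnormal} M. Mitra, \emph{Cannon--Thurston maps for hyperbolic group extensions}, Topology 37 (1998).
\bibitem{Mtrees} M. Mitra, \emph{Cannon--Thurston maps for trees of hyperbolic metric spaces}, J. Differential Geom. 48 (1998).
\bibitem{Msurvey} M. Mitra, \emph{Coarse extrinsic geometry: a survey}, Geom. Topol. Monogr. 1 (1998), 341--364.
\bibitem{Osin} D. Osin, \emph{Relatively hyperbolic groups: intrinsic geometry, algebraic properties, and algorithmic problems}, Mem. Amer. Math. Soc. 179 (2006).
\bibitem{Rips} E. Rips, \emph{Subgroups of small cancellation groups}, Bull. London Math. Soc. 14 (1982).
\bibitem{Ruzzo} W. Ruzzo, \emph{Tree-size bounded alternation}, J. Comput. System Sci. 21 (1980).
\bibitem{SBR} M. Sapir, J.-C. Birget and E. Rips, \emph{Isoperimetric and isodiametric functions of groups}, Ann. of Math. 156 (2002).
\end{thebibliography}

\end{document}
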